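# Type I blow-up and universal bounds for subcritical fractional parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $(\partial_t+(-\Delta)^s)^\alpha u=|u|^{p-1}u$ for $0<s\le1$, $0<\alpha<2$ and all Sobolev subcritical $p$. We prove that every finite-time blow-up is of type I, with a universal constant and with no assumption on sign, symmetry or decay. For $\alpha=1$ the upper bound also holds for the Dirichlet problem in an arbitrary open set. For nonnegative solutions we prove the optimal Liouville theorem and universal pointwise bounds. In particular, the theorems of Giga–Matsui–Sasayama and of Quittner hold for the fractional heat equation. The proofs use no monotonicity formula.

## 1. Introduction

We consider

$$\mathcal Lu=|u|^{p-1}u,\qquad \mathcal L=(\partial_t+(-\Delta)^s)^\alpha,\tag{1.1}$$

under the standing assumptions

$$n\ge1,\qquad 0<s\le1,\qquad 0<\alpha<2,\qquad p>1,\qquad (n-2s\alpha)p<n+2s\alpha .\tag{1.2}$$

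For $s=1$, $\mathcal L$ is the fully fractional heat operator. Taliaferro [T] began the study of pointwise bounds and blow-up for nonlinear problems with this operator. For $\alpha=1$, (1.1) is the fractional heat equation $u_t+(-\Delta)^su=|u|^{p-1}u$.

Put $\beta=\alpha/(p-1)$. Equation (1.1) has spatially constant solutions $c(T-t)^{-\beta}$, and blow-up at this rate is called *type I*. The two basic questions are whether faster blow-up can occur, and whether nonnegative solutions obey bounds independent of their data.

### Results

A *bounded solution on $(a,b)$* is a real function $u\in L^\infty(\mathbb R^n\times(-\infty,b))$ that satisfies (1.1) in distributions on $\mathbb R^n\times(a,b)$. Its values for $t<a$ are an arbitrary history. When $\alpha=1$, this includes bounded mild solutions of the Cauchy problem, extended by zero.

**Theorem 1.** *Assume (1.2). Let $0<T<\infty$, and let $u$ be a bounded solution on $(0,b)$ for every $b<T$. Suppose that $N(t):=\|u\|_{L^\infty(\mathbb R^n\times(-\infty,t))}\to\infty$ as $t\uparrow T$. Then*

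$$c\le\liminf_{t\uparrow T}(T-t)^\beta N(t)\le\limsup_{t\uparrow T}(T-t)^\beta N(t)\le C,$$

*where $c,C>0$ depend only on $n,s,\alpha,p$.*

For an open set $\mathcal O\subset\mathbb R^n$, let $V$ be the closure of $C_c^\infty(\mathcal O)$ in $H^s(\mathbb R^n)$. Let $A_{\mathcal O}$ be the self-adjoint operator in $L^2(\mathcal O)$ associated with the form $\|(-\Delta)^{s/2}v\|_{L^2}^2$ on $V$. For $s=1$ this is the Dirichlet Laplacian.

**Theorem 2.** *Assume (1.2) with $\alpha=1$, and let $\mathcal O$ be any open set. Let $u$ be the mild solution of $u_t+A_{\mathcal O}u=|u|^{p-1}u$ with $u(0)\in L^2\cap L^\infty(\mathcal O)$. If $u$ blows up at $T<\infty$, then*

$$\limsup_{t\uparrow T}(T-t)^{1/(p-1)}\|u(t)\|_{L^\infty}\le C(n,s,p).$$

Let $P_t$ be the kernel of $e^{-t(-\Delta)^s}$. The fundamental solution of $\mathcal L$ is

$$K(x,t)=\frac{t^{\alpha-1}}{\Gamma(\alpha)}P_t(x)\mathbf 1_{t>0}.$$

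A *potential solution* in an open set $\Omega\subset\mathbb R^{n+1}$ is a locally bounded Borel function $u\ge0$ such that

$$u=K*(u^p\mathbf 1_\Omega)+K*\mu\quad\text{at every point of }\Omega,$$

for some measure $\mu\ge0$ on the complement of $\Omega$. This localizes the notion of solution used in [T]. Distances are measured in the metric $\varrho((x,t),(x',t'))=\max(|x-x'|^s,|t-t'|^{1/2})$.

**Theorem 3.** *Assume (1.2). Every potential solution in $\Omega$ satisfies*

$$u(z)\le C(n,s,\alpha,p)\,\varrho(z,\Omega^c)^{-2\beta}.$$

*The only potential solution in $\mathbb R^{n+1}$ is $0$. The only bounded nonnegative distributional solution in $\mathbb R^{n+1}$ is $0$.*

For example, every locally bounded nonnegative mild solution of $u_t+(-\Delta)^su=u^p$ on $\mathbb R^n\times(0,T)$ satisfies

$$u(x,t)\le C\big(t^{-1/(p-1)}+(T-t)^{-1/(p-1)}\big),$$

whatever its initial data. Likewise, in the setting of [T], solutions of $(\partial_t-\Delta)^\alpha u=u^p$ that are nonnegative and locally bounded for $t>0$ satisfy $u\le Ct^{-\beta}$.

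The condition on $p$ cannot be relaxed to include equality. At $p=\frac{n+2s\alpha}{n-2s\alpha}$, a multiple of $(1+|x|^2)^{-(n-2s\alpha)/2}$ is a stationary potential solution (see [L]). For $s=\alpha=1$, $n=4$, $p=3$, faster blow-up occurs [Sc]. We prove nothing for $\alpha\ge2$.

### Previous results

*The classical equation $s=\alpha=1$.* Giga and Kohn [GK] proved the type I rate for nonnegative solutions. Giga, Matsui and Sasayama [GMS] removed the sign condition, in $\mathbb R^n$ and in convex domains. Miura, Takahashi and Zhanpeisov [MTZ] treated smooth non-convex domains. Quittner [Q1] proved the optimal Liouville theorem, which gives universal bounds by [PQS]. These proofs rest on the Giga–Kohn monotonicity formula or a perturbation of it.

*The fully fractional equation $s=1$, $\alpha<1$.* Ferreira and de Pablo [FP] found the Fujita exponent and studied rates for nonnegative solutions. The Liouville theorem for $\alpha=1/2$ is due to Quittner [Q2]. Guo, Ouyang and Xie [GOX] recently proved the optimal Liouville theorem and universal bounds for nonnegative classical solutions, for $0<\alpha<1$ and $n\ge2$. Sire, Wei, Wu and Ye [SWWY] proved Giga–Kohn classification theorems for sign-changing solutions, assuming a type I bound.

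*The fractional heat equation $\alpha=1$, $s<1$.* Nonexistence of positive global solutions for $p\le1+2s/n$ is due to Sugitani [Su]. Deng, Sire, Wei and Wu [DSWW] found a monotonicity formula for $s=1/2$ and a restricted range of $p$, for solutions assumed to be of type I. To my knowledge, neither the type I rate nor the Liouville theorem was known in the full subcritical range for any $s<1$. The upper rate in [MT], for instance, is conditional.

### What is new

- Theorem 1 is new for sign-changing solutions whenever $(s,\alpha)\ne(1,1)$. For $s<1$ or $\alpha>1$ it is new even for positive solutions.
- Theorem 2 is new for $s<1$. For $s=1$ it removes all regularity assumptions on the domain.
- Theorem 3 is new for all $s<1$ and for all $1<\alpha<2$.

The main tool is a local energy inequality (Proposition 6), proved directly from the symbol of $\mathcal L$. It implies that the energy at a fixed spatial scale grows by at most a bounded factor in unit time, up to errors that are *sublinear* in the energy. Passing to a smaller scale $\delta$ gains a positive power of $\delta$, by subcriticality. Because the errors are sublinear, their constants may depend arbitrarily on $\delta$. The result is a contraction for a Morrey norm (Lemma 8), which replaces the monotonicity formula.

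Morrey bounds derived from the monotonicity formula were used for the classical equation in [So]. In deducing Theorem 3 from Proposition 6, I use the idea of [GOX] of bounding superlevel sets by the dissipation, together with the doubling argument of [PQS].

## 2. Preliminaries

Constants $c,C$ are *universal*, meaning that they depend only on $n,s,\alpha,p$, unless a further dependence is shown. We write $f=|u|^{p-1}u$, $z=(x,t)$, and

$$d=\frac n{2s},\qquad \theta=\beta(p+1)-d=\alpha+2\beta-d .$$

The last condition in (1.2) says exactly that $\theta>0$.

Let $r\circ z=(r^{1/2s}x,rt)$, and let $Q_r(z)=B_{r^{1/2s}}(x)\times(t-r,t+r)$. This is the $\varrho$-ball of radius $\sqrt r$, and it has measure $cr^{d+1}$. We write $Q_r=Q_r(0)$. The rescaling $u_{z,r}(z')=r^\beta u(z+r\circ z')$ preserves the equation. The scale-invariant energy is

$$m(z,r)=r^{\theta-1}\int_{Q_r(z)}|u|^{p+1}=\int_{Q_1}|u_{z,r}|^{p+1}.$$

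For a kernel $G$, put $G_h(z)=h^{-d-1}G(h^{-1}\circ z)$.

Let $\|w\|_{L^q_{ul}}=\sup_z\|w\|_{L^q(Q_1(z))}$. Then $\|G*w\|_{L^q_{ul}}\le\|G\|_{L^1}\|w\|_{L^q_{ul}}$. A bounded solution on $(a,b)$ is extended by zero for $t\ge b$, and we set

$$X=1+\|u\|_{L^{p+1}_{ul}}^{p+1}<\infty .$$

Finally, write $\omega=|\xi|^{2s}+i\tau$ and $\langle\cdot\rangle=1+|\cdot|$, and define

$$\|w\|_\gamma=\|\langle\omega\rangle^\gamma\hat w\|_{L^2},\qquad \sigma=\frac{\alpha-1}2,\qquad\sigma_+=\max(\sigma,0)<\frac\alpha4 .$$

We normalize so that $\|w\|_0=\|w\|_{L^2}$.

### The operator and a parametrix

The symbol of $\mathcal L$ is the principal power $\omega^\alpha$, and

$$\omega^\alpha=(1+\omega)^2\sum_{j\ge0}(-1)^j\binom\alpha j(1+\omega)^{\alpha-2-j}.$$

The coefficients are absolutely summable, and each negative power of $1+\omega$ is the Fourier transform of a probability density supported in $t\ge0$. By the same expansion, $|\xi|^{2s}/(1+|\xi|^2)$ is the transform of a finite measure. So the kernel of $\mathcal L$ is a finite sum of derivatives of finite measures supported in $t\ge0$. Therefore $\mathcal L$ is causal, acts on bounded functions, commutes with $L^1$ convolutions, and takes bounded pointwise convergence to convergence in distributions.

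Let $Y_\gamma=t_+^{\gamma-1}/\Gamma(\gamma)$ be the Riemann–Liouville distributions, so that $Y_{-\alpha}*Y_\alpha=\delta_0$. The spatial Fourier transform of the kernel of $\mathcal L$ is $Y_{-\alpha}(t)e^{-t|\xi|^{2s}}$. In particular, this kernel equals $Y_{-\alpha}(t)P_t(x)$ for $t>0$.

For $s<1$ we use the standard estimates (see [BJ])

$$P_t(x)\asymp\frac t{(t^{1/2s}+|x|)^{n+2s}},\qquad|\nabla P_t|\le\frac{CP_t}{t^{1/2s}+|x|},\qquad|\partial_tP_t|\le\frac{CP_t}t.\tag{2.1}$$

For all $s\le1$, every space-time derivative of $P_t$ is bounded in $L^1(dx)$ uniformly for $t\ge1/2$.

Fix a smooth nonincreasing $\eta$ with $\eta=1$ for $t\le1/2$ and $\eta=0$ for $t\ge1$. Put $K^h=\eta(t/h)K$. By the semigroup property, $\mathcal LK^h=\delta_0-\nu_h$, where $\nu(x,t)=\nu^0(t)P_t(x)$ and

$$\nu^0=Y_{-\alpha}*((1-\eta)Y_\alpha)=\delta_0-Y_{-\alpha}*(\eta Y_\alpha).$$

The first formula shows that $\nu^0$ is smooth and vanishes for $t\le1/2$. The second shows that it and its derivatives are $O(t^{-1-\alpha})$. Hence all derivatives of $\nu$ are integrable, and

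$$\|K^h\|_{L^1}=Ch^\alpha,\qquad|\nu_h|\le Ch^{-\alpha}K.\tag{2.2}$$

Every bounded solution on $(a,b)$ satisfies

$$u=K^h*f+\nu_h*u\qquad\text{for }a+h<t<b.\tag{2.3}$$

In particular, it is uniformly continuous on $\mathbb R^n\times(a',b)$ for each $a'>a$.

**Lemma 4.** *Let $u$ be a bounded solution on a finite interval $(a,b)$, and let $\zeta\in C_c^\infty(\mathbb R^n\times(a,b))$. Then:*

1. *$u_t$ is locally bounded in $\mathbb R^n\times(a,b)$;*
2. *$\|\zeta u\|_{\alpha/2}<\infty$;*
3. *$\|\zeta u\|_{\sigma_+}^2\le C_{\zeta,a}X^\kappa$, where $\kappa=\frac34+\frac1{2(p+1)}<1$.*

*The bounds in 2 and 3 are uniform over spatial translates of $\zeta$.*

*Proof.* Let $q(t)=\varepsilon^{-1}\|u(t)-u(t-\varepsilon)\|_{L^\infty}$. By (2.3), for $h<t-a-\varepsilon$,

$$q(t)\le C_uh^\alpha\sup_{(t-h,t)}q+C_uh^{-1}.$$

Take $h=\lambda(t-a-\varepsilon)$ with $\lambda\le1/2$. The finite number $M=\sup_{a+\varepsilon<t<b}(t-a-\varepsilon)q(t)$ then satisfies

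$$M\le2C_u\lambda^\alpha(b-a)^\alpha M+C_u/\lambda .$$

For small $\lambda$ this bounds $M$ independently of $\varepsilon$, which proves 1.

For $h\le1$ we have $(h\langle\omega\rangle)^2\le C(1+|h\tau|^2+|h^{1/2s}\xi|^4)$. Differentiating the kernel $\nu_h$ therefore gives

$$\|\zeta\,(\nu_h*u)\|_2\le C_\zeta h^{-2}\|u\|_{L^2_{ul}}.$$

For small $h$ we also have $\|\zeta(u-\nu_h*u)\|_0\le Ah^\gamma$ in two cases. By (2.2) and (2.3), it holds with $\gamma=\alpha$ and $A$ depending on $\|u\|_{L^\infty}$. It also holds with $\gamma=\alpha/2$ and $A=C_\zeta X^{1/2}$, because

$$\|\zeta(u-\nu_h*u)\|_0^2\le\|\zeta(u-\nu_h*u)\|_{L^{p+1}}\|\zeta\,(K^h*f)\|_{L^{(p+1)/p}}\le C_\zeta Xh^\alpha .$$

In both cases we may assume $A\ge C_\zeta\|u\|_{L^2_{ul}}$. The $L^2$ norm of $\widehat{\zeta u}$ on $\{\langle\omega\rangle\ge R\}$ is then at most $A(h^\gamma+(Rh)^{-2})$.

For large $R$ take $h=R^{-2/(2+\gamma)}$, and sum over dyadic $R$. This gives $\|\zeta u\|_{\gamma'}\le C_{\zeta,a,\gamma'}A$ for $\gamma'<2\gamma/(2+\gamma)$. Since $\alpha<2$, the first case allows $\gamma'=\alpha/2$, which proves 2.

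The second case gives $\|\zeta u\|_{\alpha/3}^2\le C_{\zeta,a}X$. Interpolating with $\|\zeta u\|_0^2\le C_\zeta X^{2/(p+1)}$ gives $\|\zeta u\|_{\alpha/4}^2\le C_{\zeta,a}X^\kappa$, which proves 3. ∎

## 3. The local energy inequality

**Lemma 5.** *Let $\phi\in C_c^\infty(\mathbb R^n)$ and $\chi\in C_c^\infty(\mathbb R)$. Multiplication by $\phi(x)$ or by $\chi(t)$ is bounded in every norm $\|\cdot\|_\gamma$, and*

$$\|[\mathcal L,\phi]w\|_{-\sigma}\le C_\phi\|w\|_{\alpha/2},\qquad\|[\mathcal L,\chi]w\|_{-\sigma}\le C_\chi\|w\|_\sigma .\tag{3.1}$$

*Suppose that $w$ is supported in $F\times\mathbb R$, where $F$ is compact and at distance $R\ge1$ from $\operatorname{supp}\phi$. Then, with $\epsilon=2s\min(1,\alpha)$,*

$$\|\phi\mathcal Lw\|_{-\sigma}\le C_\phi|F|^{1/2}R^{-n-\epsilon}\|w\|_{\sigma_+}.\tag{3.2}$$

*Proof.* In the closed right half-plane,

$$|\omega^\alpha-\omega'^\alpha|\le C|\omega-\omega'|(|\omega|+|\omega'|)^{\alpha-1}\le C\langle\omega-\omega'\rangle(\langle\omega\rangle+\langle\omega'\rangle)^{\alpha-1}.\tag{3.3}$$

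Let $\omega'=|\xi'|^{2s}+i\tau'$. The ratio $\langle\omega\rangle/\langle\omega'\rangle$ and its inverse are at most $C\langle\xi-\xi'\rangle^2\langle\tau-\tau'\rangle$. Since $\hat\phi$ and $\hat\chi$ decay rapidly, Young's inequality gives the statement on multiplication.

If $\xi=\xi'$, then (3.3) bounds $\langle\omega\rangle^{-\sigma}|\omega^\alpha-\omega'^\alpha|\langle\omega'\rangle^{-\sigma}$ by a constant times a power of $\langle\tau-\tau'\rangle$, because $2\sigma=\alpha-1$.

If $\tau=\tau'$, we use $s\le1$ to get

$$|\omega-\omega'|\le|\xi-\xi'|^s(|\xi|^s+|\xi'|^s)\le C\langle\xi-\xi'\rangle^2\langle\omega'\rangle^{1/2}.$$

Then $\langle\omega\rangle^{-\sigma}|\omega^\alpha-\omega'^\alpha|\langle\omega'\rangle^{-\alpha/2}$ is bounded by a constant times a power of $\langle\xi-\xi'\rangle$, because $-\sigma+\frac12+(\alpha-1)-\frac\alpha2=0$. Young's inequality gives (3.1).

For (3.2), fix $\tau$ and put $M(\xi)=\omega^\alpha-(i\tau)^\alpha$. The subtracted constant does not contribute, since the supports are disjoint. For every multi-index $\ell$,

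$$|\xi|^{|\ell|}|\partial^\ell M|\le C_\ell|\omega|^{\alpha-1}|\xi|^{2s}\le C_\ell\langle\tau\rangle^{2\sigma}\max(|\xi|^\epsilon,|\xi|^4).$$

Decompose $M$ smoothly into dyadic pieces $|\xi|\asymp\lambda$. For every $k$, the kernel of such a piece and its gradient are bounded by

$$C_k\langle\tau\rangle^{2\sigma}\lambda^n\max(\lambda^\epsilon,\lambda^5)(1+\lambda|x|)^{-k}.$$

For $|x|\ge1$ and large $k$, the sum over $\lambda$ is at most $C\langle\tau\rangle^{2\sigma}|x|^{-n-\epsilon}$. Let a tilde denote the Fourier transform in time. We obtain

$$\|\phi\,\widetilde{\mathcal Lw}(\cdot,\tau)\|_{H^1(\mathbb R^n)}\le C_\phi\langle\tau\rangle^{2\sigma}R^{-n-\epsilon}|F|^{1/2}\|\tilde w(\cdot,\tau)\|_{L^2}.$$

Now use $\langle\omega\rangle^{-\sigma}\le C\langle\tau\rangle^{-\sigma}\langle\xi\rangle$ and $\langle\tau\rangle^\sigma\le\langle\omega\rangle^{\sigma_+}$, and integrate in $\tau$. ∎

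From now on fix $\phi\in C_c^\infty(B_3)$ with $0\le\phi\le1$ and $\phi=1$ on $B_2$. For a bounded, compactly supported $q(t)\ge0$, define

$$I(q)=\sup_{y\in\mathbb R^n}\int\phi(x-y)^2q(t)|u|^{p+1}\,dx\,dt .$$

This functional is monotone and sublinear. We write $q_\pm=\max(\pm q,0)$.

**Proposition 6.** *Let $u$ be a bounded solution on a finite interval $(a,b)$. Let $\chi\in C_c^\infty(a,b)$ be real, and put $v_y=\phi(x-y)\chi(t)u$. Then*

$$\sup_y\|\partial_tv_y\|_\sigma^2+I\big((\chi\chi')_-\big)\le C_0\,I\big(\chi^2+(\chi\chi')_+\big)+C_\chi X^\kappa .\tag{3.4}$$

*The constant $C_0$ is universal, and in particular independent of $\chi$. The constant $C_\chi$ may depend on $\chi,a,b$, but not on $u$.*

*Proof.* Put $D=\sup_y\|\partial_tv_y\|_\sigma^2$ and $E=\sup_y\|v_y\|_{\alpha/2}^2$. By Lemma 4, $E<\infty$ and $\partial_tv_y\in L^2$. We write the estimates for $y=0$; they are uniform in $y$. With $\zeta=\phi\chi$ and $v=\zeta u$,

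$$\mathcal Lv=\zeta f+g,\qquad g=[\mathcal L,\zeta]u .\tag{3.5}$$

*Step 1: the commutator.* We claim that

$$\|g\|_{-\sigma}^2\le CE+C_\chi X^\kappa .\tag{3.6}$$

Choose $\phi_1\in C_c^\infty(B_5)$ equal to $1$ on $B_4$. Choose $\bar\chi\in C_c^\infty(a,b)$ equal to $1$ near the convex hull of $\operatorname{supp}\chi$. Then

$$g=[\mathcal L,\phi](\chi\phi_1u)+\phi[\mathcal L,\chi](\bar\chi\phi_1u)-\zeta\mathcal L(\bar\chi(1-\phi_1)u)-\zeta\mathcal L((1-\bar\chi)u).$$

We estimate the four terms in the norm $\|\cdot\|_{-\sigma}$.

- The function $\phi_1$ is a finite sum of test functions multiplied by translates of $\phi$. Hence $\|\chi\phi_1u\|_{\alpha/2}\le CE^{1/2}$, and (3.1) bounds the first term by $CE^{1/2}$.
- The second term is at most $C_\chi X^{\kappa/2}$, by (3.1) and Lemma 4.
- For the third term, decompose with a smooth lattice partition of unity in $x$. Apply (3.2) and Lemma 4 to each piece. The factors $R^{-n-\epsilon}$ are summable, so the total is at most $C_\chi X^{\kappa/2}$.
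- The fourth term is $-\zeta\,G*((1-\bar\chi)u)$, where $G$ is $Y_{-\alpha}(t)P_t(x)$ smoothly cut off near $t=0$. All derivatives of $G$ are integrable. So this term has $H^1(\mathbb R^{n+1})$ norm at most $C_\chi\|u\|_{L^2_{ul}}\le C_\chi X^{\kappa/2}$. That norm dominates $\|\cdot\|_{-\sigma}$.

This proves (3.6).

*Step 2: testing with $v_t$.* Since $0<\alpha<2$, we have $\sin(\alpha\vartheta)\ge c\sin\vartheta$ on $[0,\pi/2]$. Therefore

$$\tau\operatorname{Im}\omega^\alpha\ge c\tau^2|\omega|^{\alpha-1}\ge c\tau^2\langle\omega\rangle^{2\sigma}-C .$$

Integration by parts in time gives

$$\int\zeta fv_t=\frac{p-1}{p+1}\int\phi^2\chi\chi'|u|^{p+1}.$$

Multiply the Fourier transform of (3.5) by $\overline{i\tau\hat v}$, integrate over $|\omega|\le R$, and take real parts. Estimate the term with $g$ by Young's inequality, absorb its $v_t$ part on the left, and let $R\to\infty$. This gives

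$$c\|v_t\|_\sigma^2\le\frac{p-1}{p+1}\int\phi^2\chi\chi'|u|^{p+1}+C\|g\|_{-\sigma}^2+C\|v\|_0^2 .$$

Taking suprema in $y$, we find that $D<\infty$ and

$$D+I((\chi\chi')_-)\le C\,I((\chi\chi')_+)+CE+C_\chi X^\kappa .\tag{3.7}$$

*Step 3: testing with $v$.* For every $\varepsilon>0$,

$$\langle\omega\rangle^\alpha\le2\operatorname{Re}\omega^\alpha+\varepsilon\tau^2\langle\omega\rangle^{2\sigma}+C_\varepsilon .$$

Indeed, if $|\arg\omega|\le\pi/8$, then $2\operatorname{Re}\omega^\alpha\ge\sqrt2|\omega|^\alpha$. Otherwise $|\tau|\ge c|\omega|$, and the second term grows like $|\omega|^{\alpha+1}$.

Pairing (3.5) with $v$ therefore yields

$$\|v\|_{\alpha/2}^2\le2\int\zeta^2|u|^{p+1}+2\|g\|_{-\sigma}\|v\|_\sigma+\varepsilon\|v_t\|_\sigma^2+C_\varepsilon\|v\|_0^2 .$$

By (3.6) and Lemma 4, $2\|g\|_{-\sigma}\|v\|_\sigma\le E/2+C_\chi X^\kappa$. Hence

$$E\le4I(\chi^2)+2\varepsilon D+C_{\varepsilon,\chi}X^\kappa .$$

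Insert this in (3.7) and choose a small universal $\varepsilon$. ∎

**Corollary 7.** *Let $\psi=\partial_t^2\Psi$ with $\Psi\in C_c^\infty(\mathbb R^{n+1})$. There is $h_\Psi>0$ such that every bounded solution on $(-4,4)$ satisfies*

$$\int_{Q_1}|\psi_h*u|^2\le C_\Psi h^{\alpha+1}X\qquad(0<h\le h_\Psi).$$

*Proof.* Fix $\chi\in C_c^\infty(-4,4)$ with $\chi=1$ on $[-2,2]$. By (3.4), $\|\partial_tv_0\|_\sigma^2\le CX$. For small $h$ we have $\psi_h*u=\psi_h*v_0$ on $Q_1$. Moreover,

$$|\widehat{\psi_h}|^2\le C_\Psi(h\tau)^4(1+h|\omega|)^{\alpha-3}\le C_\Psi h^{\alpha+1}\tau^2\langle\omega\rangle^{2\sigma}.$$

Plancherel's theorem finishes the proof. ∎

## 4. Proof of Theorem 1

**Lemma 8 (contraction).** *There are universal constants $\delta\in(0,1)$ and $C_*>0$ with the following property. Let $u$ be a bounded solution on $(-4,2\delta)$. Suppose that $m((x,t),r)\le S$ whenever $r\le1$ and $t+2r\le2\delta$. Then*

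$$m(0,\delta)\le\tfrac12S+C_* .$$

*Proof.* Let $\delta\in(0,1)$, and apply Proposition 6 on the interval $(-4,3\delta/2)$. Each set $Q_1(z)\cap\{t<3\delta/2\}$ is covered by $C_\delta$ cylinders $Q_{\delta/4}(x,t)$ with $t\le3\delta/2$. Thus $X\le C_\delta(1+S)$.

Fix a smooth $\chi_0$ that equals $0$ for $t\le-3$ and $1$ for $t\ge-2$. Fix a smooth nonincreasing $\chi_1$ that equals $1$ for $t\le-2$ and $0$ for $t\ge5/4$, with $\chi_1\chi_1'<0$ on $[-1,1]$. Take

$$\chi(t)=e^{-2C_0t}\chi_0(t)\chi_1(t/\delta).$$

For $t\ge-2$ we have $-\chi\chi'\ge2C_0\chi^2$. For $t\le-2$ the function $\chi$ does not depend on $\delta$. Hence

$$C_0\big(\chi^2+(\chi\chi')_+\big)\le\tfrac12(\chi\chi')_-+C\mathbf 1_{[-3,-2]},$$

with $C$ independent of $\delta$. The cylinders $Q_1(x,-5/2)$ give $I(\mathbf 1_{[-3,-2]})\le CS$. So (3.4) implies

$$I((\chi\chi')_-)\le CS+C_\delta(1+S)^\kappa .$$

On $[-\delta,\delta]$ we have $(\chi\chi')_-\ge c/\delta$. Consequently

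$$m(0,\delta)\le C\delta^\theta I((\chi\chi')_-)\le C_1\delta^\theta S+C_\delta(1+S)^\kappa,$$

with $C_1$ independent of $\delta$. Since $\theta>0$, we can fix $\delta$ with $C_1\delta^\theta\le1/4$. Since $\kappa<1$, the last term is at most $S/4+C_*$. ∎

**Proposition 9.** *Let $u$ be as in Theorem 1. There is $r_u>0$ such that $m((x,t),r)\le3C_*$ whenever $r\le r_u$ and $t+2r<T$.*

*Proof.* For $b<T$ put

$$S_b(\rho)=\sup\{m((x,t),r):\ r\le\rho,\ t+2r\le b\}.$$

This is finite, because $m((x,t),r)\le Cr^{\beta(p+1)}N(t+r)^{p+1}$. Choose $\rho_0\le T/10$ so small that $m\le C_*$ for all cylinders of size $r\le\rho_0$ contained in $\{t<T/2\}$.

Let $\rho\le\rho_0$, $r\le\delta\rho$ and $t+2r\le b$. If $t<4\rho_0$, then $m(z,r)\le C_*$ by the choice of $\rho_0$. Otherwise Lemma 8 applies to $u_{z,r/\delta}$ with $S=S_b(\rho)$. Thus

$$S_b(\delta\rho)\le\tfrac12S_b(\rho)+C_*\qquad(\rho\le\rho_0).\tag{4.1}$$

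The admissible cylinders with $\delta\rho_0<r\le\rho_0$ lie in $\{t<T-\delta\rho_0\}$. On them $m\le B$, where $B\ge2C_*$ does not depend on $b$. Hence

$$S_b(\rho_0)\le\max\big(B,\tfrac12S_b(\rho_0)+C_*\big),$$

and so $S_b(\rho_0)\le B$. Iterating (4.1) gives $S_b(\delta^j\rho_0)\le2^{-j}B+2C_*$. Choose $j$ with $2^{-j}B\le C_*$, and let $b\uparrow T$. ∎

**The upper bound.** Suppose that no universal constant works. For each integer $j\ge1$ there is then a solution with $\limsup(T-t)^\beta N(t)>(10j)^\beta$. For this solution choose $t$ such that

$$T-t<\min(r_u,T/2),\qquad N(t)>2N(T/2),\qquad r:=N(t)^{-1/\beta}<\frac{T-t}{10j}.$$

Choose $z'=(x',t')$ with $T/2<t'<t$ and $|u(z')|\ge N(t)/2$, and let $u_j=u_{z',r}$. This is a bounded solution on $(-10j,10j)$, with

$$|u_j|\le1\ \text{ for }t\le0,\qquad|u_j(0)|\ge\tfrac12 .$$

By Proposition 9, its energies satisfy

$$m((x,t),\rho)\le3C_*\qquad(\rho\le j,\ t\le8j).\tag{4.2}$$

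A subsequence of $u_j$ therefore converges weakly in $L^{p+1}_{loc}(\mathbb R^{n+1})$ to some $U$. The convergence is also weak-$*$ in $L^\infty(\{t<0\})$.

Apply Corollary 7 to $(u_j)_{0,j}$ on $(-4,4)$, with $h=1/j$. By (4.2), $X\le1+3C_*$. Scaling back gives, for large $j$,

$$\int_{Q_j}|\psi*u_j|^2\le C_\Psi\,j^{d+1-2\beta}j^{-\alpha-1}=C_\Psi\,j^{-\theta}\longrightarrow0 .$$

Since $\Psi$ is arbitrary, $U_{tt}=0$. Since $U$ is bounded for $t<0$, it does not depend on $t$. Now (4.2) gives

$$2\rho^\theta\int_{|x|<\rho^{1/2s}}|U|^{p+1}\,dx\le3C_*\qquad\text{for all }\rho>0,$$

so $U=0$.

On the other hand, fix $h$ with $\|K^h\|_{L^1}\le1/4$. By (2.3), $|\nu_h*u_j(0)|\ge1/4$ for large $j$. This contradicts the weak-$*$ convergence of $u_j$ to $0$ in $\{t<0\}$.

**The lower bound.** Let $t_0$ be close to $T$, and use (2.3) with $h=2(T-t_0)$. The kernel $\nu_h$ vanishes for $t\le h/2$. So there is a universal $C_2\ge1$ with

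$$N(t)\le C_2(T-t_0)^\alpha N(t)^p+C_2N(t_0)\qquad(t_0<t<T).$$

The function $N$ is continuous and unbounded on $(0,T)$, so we can choose $t$ with $N(t)=2C_2N(t_0)$. This gives $(T-t_0)^\alpha N(t_0)^{p-1}\ge c$, and Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

Here $\alpha=1$ and $\sigma=0$. Extend $u$ by zero outside $\mathcal O$ and for $t<0$. Maximal $L^2$ regularity gives $u_t\in L^2_{loc}((0,T);L^2)$. Since $u$ is bounded before time $T$, it follows that $f\in H^1_{loc}((0,T);L^2)$. The energy estimate for time differences then gives $u\in H^1_{loc}((0,T);V)$.

We first check that Proposition 6 still holds. The regularity just stated replaces parts 1 and 2 of Lemma 4. Part 3 is Hölder's inequality, since $\sigma_+=0$. The distribution $\mu=\mathcal Lu-f$ belongs to $L^2_{loc}((0,T);H^{-s})$ and annihilates $V$ for almost every $t$. Equation (3.5) acquires the extra term $\zeta\mu$. Its pairings with $v$ and $v_t$ vanish, because $\zeta v$ and $\zeta v_t$ belong to $L^2(\mathbb R;V)$. The rest of the proof is unchanged, and the constants do not depend on $\mathcal O$.

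Lemma 8 and Proposition 9 use only Proposition 6 and rescaling, so they also hold.

Suppose the theorem fails, and construct $u_j$ as in Section 4. The open sets may vary with $j$. Proposition 6, applied to $(u_j)_{0,j}$, gives

$$\int_{Q_j}\big|\partial_t|u_j|\big|^2\le\int_{Q_j}|\partial_tu_j|^2\le Cj^{-\theta}.$$

Every weak limit of $|u_j|$ is therefore independent of $t$. By (4.2) it is zero.

The Dirichlet semigroup is dominated by the free one: $|e^{-hA_{\mathcal O}}w|\le P_h*|w|$, with spatial convolution (see [O, Chapter 2]). By Duhamel's formula, $|u_j(t)|\le P_h*|u_j(t-h)|+h$ for $-1<t\le0$ and $h\le1$. Average this over $h\in(1/8,1/4)$.

The corresponding averaged inequality for $u$ holds almost everywhere, so we may choose $z'$ among the points where it holds. Then

$$8\int_{1/8}^{1/4}\int_{\mathbb R^n}P_h(x)|u_j(x,-h)|\,dx\,dh\ge\tfrac14 .$$

This contradicts the weak-$*$ convergence of $|u_j|$ to $0$ in $\{t<0\}$. ∎

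## 6. Proof of Theorem 3

We use the following elliptic theorem [L, Theorem 1.4]. *If $0<\gamma<n$ and $1<p<\frac{n+\gamma}{n-\gamma}$, then $U=|x|^{\gamma-n}*U^p$ has no positive locally bounded solution on $\mathbb R^n$.*

The integral $\int_0^\infty K(x,t)\,dt$ equals $c|x|^{2s\alpha-n}$ if $2s\alpha<n$, and it is infinite otherwise. Hence:

**(E)** A time-independent potential solution in $\mathbb R^{n+1}$ is zero.

### Compactness

**Lemma 10.** *A bounded function $U\ge0$ solves $\mathcal LU=U^p$ in $\mathbb R^{n+1}$ if and only if $U=K*U^p$ almost everywhere.*

*Proof.* Under either assumption $K*U^p$ is bounded. In the first case this follows from (2.3) and monotone convergence. By (2.2), $|\nu_h|*U^p\to0$ uniformly as $h\to\infty$. By Hölder's inequality, also $\nu_h*U\to0$. Now let $h\to\infty$ in (2.3) for one implication, and in $\mathcal L(K^h*U^p)=U^p-\nu_h*U^p$ for the other. ∎

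**Lemma 11.** *Let $e=(0,1)$, let $w\notin Q_2$, and let $z=(x,t)$ with $|x|,|t|\le1/4$. Then*

$$|K(w+z)-K(w)|\le C\big(|x|+|t|^{\min(1,\alpha)}\big)K(w+e).$$

*Proof.* Write $w=(y,t_0)$. If $t_0\le-1/4$, the left side vanishes. Otherwise $t_0\ge2$ or $|y|\ge\sqrt2$, and $K$ is continuous on the box $|y'-y|\le1/4$, $|t'-t_0|\le1/4$. It suffices to show that, at points of this box with $t'>0$,

$$|\nabla_xK|\le CK(w+e),\qquad|\partial_tK|\le C\big(1+t'^{\min(1,\alpha)-1}\big)K(w+e).$$

Let $s<1$. In the box, $t'^{1/2s}+|y'|$ is at least $1$ and is comparable to $(1+t_0)^{1/2s}+|y|$. By (2.1),

$$K(y',t')\le C\Big(\frac{t'}{1+t_0}\Big)^\alpha K(w+e).$$

The derivative bounds in (2.1) now give the claim.

Let $s=1$. We have $1+t_0\ge(t'+\frac12)+\frac14$, so the Cauchy–Schwarz inequality gives $\frac{|y|^2}{1+t_0}\le\frac{|y'|^2}{t'+1/2}+C$. Therefore

$$\frac{|\nabla_{x,t}K(y',t')|}{K(w+e)}\le C\Big(1+\frac1{t'}+\frac{|y'|^2}{t'^2}\Big)\Big(\frac{t'}{1+t'}\Big)^{\alpha-1-n/2}\exp\Big(-\frac{|y'|^2}{4t'(2t'+1)}\Big).$$

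This is bounded for $t'\ge1$. It is also bounded for $t'<1$, because then $|y'|\ge1$. ∎

**Lemma 12.** *Let $u_j\le M$ be potential solutions in $Q_{L_j}$, where $L_j\to\infty$. Then a subsequence converges at every point to a bounded potential solution in $\mathbb R^{n+1}$.*

*Proof.* Pass to a subsequence along which $u_j(0)$ converges and $u_j^p\mathbf 1_{Q_{L_j}}$ converges weak-$*$ in $L^\infty$. For fixed $R$ and large $j$, write

$$u_j=K*(u_j^p\mathbf 1_{Q_{2R}})+H_{j,R}.$$

The first term converges at every point, since $K\in L^1_{loc}$. The second is the potential of a nonnegative measure outside $Q_{2R}$, and $H_{j,R}(0,R)\le M$. By Lemma 11 and scaling, for fixed $z$ and large $R$,

$$|H_{j,R}(z)-H_{j,R}(0)|\le\varepsilon_R(z)M,$$

where $\varepsilon_R(z)\to0$ as $R\to\infty$, independently of $j$. Hence $u_j(z)$ is a Cauchy sequence. Call its limit $U(z)$.

The nonnegative functions $U-K*(U^p\mathbf 1_{Q_{2R}})$ obey the same oscillation bound. As $R\to\infty$ they decrease to a constant $H\ge0$, so $U=K*U^p+H$. Since $\int K=\infty$ and $H\le U\le M$, we must have $H=0$. ∎

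### Peaks

Let $h_k=4^{-k}$ for $k\in\mathbb Z$. Given $L\ge1$, call $z$ a *$k$-peak* of $u$ if

$$u(z)\ge h_k^{-\beta}\qquad\text{and}\qquad u\le h_{k+1}^{-\beta}\ \text{ on }Q_{Lh_k}(z).$$

**(D)** Suppose that $u$ is bounded on $Q_{4Lh_k}(z)$ and $u(z)\ge h_k^{-\beta}$. Then for some $j\ge k$ there is a $j$-peak $z'$ with $Q_{Lh_j}(z')\subset Q_{4Lh_k}(z)$.

Indeed, if $z$ is not a $k$-peak, move to a point of $Q_{Lh_k}(z)$ where $u>h_{k+1}^{-\beta}$, and repeat. The radii $\sqrt{Lh_j}$, $j\ge k$, sum to $2\sqrt{Lh_k}$. So the process stays in $Q_{4Lh_k}(z)$, and it stops by boundedness.

### Bounded entire solutions vanish

Let $u\ge0$ be a bounded solution in $\mathbb R^{n+1}$, in either sense of Lemma 10. Fix $\Psi\in C_c^\infty$ with $\hat\Psi>0$ everywhere, for example a Gaussian times the autocorrelation of a nonzero real test function. Let $\psi=\partial_t^2\Psi$.

*Step 1: each peak dissipates.* There is a universal $L$ such that every $k$-peak $z$ satisfies

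$$\int_{Q_{Lh_k}(z)}|\psi_{h_k}*u|^2\ge L^{-1}h_k^{d+1-2\beta}.\tag{6.1}$$

Otherwise, after rescaling, for each integer $L$ there is a solution $u_L$ with

$$u_L(0)\ge1,\qquad u_L\le4^\beta\ \text{ on }Q_L,\qquad\int_{Q_L}|\psi*u_L|^2<1/L .$$

Lemma 12 gives a bounded entire potential solution $U$ with $U(0)\ge1$ and $\Psi*U_{tt}=0$. Since $\hat\Psi$ has no zeros, $U_{tt}=0$. So $U$ is independent of $t$, which contradicts (E).

*Step 2: counting peaks.* Fix this $L$, and let $X=1+\sup_z\int_{Q_1(z)}u^{p+1}$. Let $k$ be so large that $4Lh_k\le1$ and $h_k\le h_\Psi$. For $j\ge k$ and any $z_0$, Corollary 7 and a finite covering give

$$\int_{Q_9(z_0)}|\psi_{h_j}*u|^2\le Ch_j^{\alpha+1}X .$$

For each $j\ge k$, choose a maximal family of disjoint cylinders $Q_{Lh_j}(z)$ centered at $j$-peaks in $Q_4(z_0)$. These cylinders lie in $Q_9(z_0)$. By (6.1), the family has at most $CXh_j^{\alpha+2\beta-d}=CXh_j^\theta$ members.

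By (D), each point of $Q_1(z_0)\cap\{u\ge h_k^{-\beta}\}$ is within distance $2\sqrt{Lh_k}$ of a $j$-peak in $Q_4(z_0)$, for some $j\ge k$. By maximality, that peak is within $2\sqrt{Lh_j}$ of a chosen center. Summing over $j\ge k$, we conclude:

$$Q_1(z_0)\cap\{u\ge h_k^{-\beta}\}\ \text{ is covered by at most }C_3Xh_k^\theta\text{ cylinders }Q_{16Lh_k}(\cdot).\tag{6.2}$$

*Step 3: conclusion.* The set in (6.2) has measure at most $CXh_k^{\theta+d+1}=CXh_k^{\beta(p+1)+1}$. Summing over levels gives

$$\int_{Q_1(z_0)}u^{p+1}\le Ch_k^{-\beta(p+1)}+CX\sum_{j\ge k}h_j .$$

Take the supremum over $z_0$, and choose a large universal $k$ to absorb the last term. This gives $X\le C$.

For a larger universal $k$ we then have $C_3Xh_k^\theta<1$, so the set in (6.2) is empty for every $z_0$. Thus $u\le C$ with a universal constant. The same bound holds for every rescaling $u_{0,r}$, so $u\le Cr^{-\beta}$ for all $r>0$. Hence $u=0$.

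### The local estimate

Suppose the estimate of Theorem 3 fails. For each integer $L$ there are then a potential solution $u$ in some $\Omega$ and a point $z\in\Omega$ with

$$u(z)>0,\qquad\varrho(z,\Omega^c)^2>16L\,u(z)^{-1/\beta}.$$

A nonzero potential solution in $\mathbb R^{n+1}$ would also provide such points.

Choose $k$ with $h_k^{-\beta}\le u(z)<h_{k+1}^{-\beta}$. The closure of $Q_{4Lh_k}(z)$ lies in $\Omega$, so (D) gives a peak. Rescaling at this peak gives a potential solution $u_L$ in $Q_L$ with $u_L(0)\ge1$ and $u_L\le4^\beta$.

By Lemma 12, a subsequence converges to a nonzero bounded potential solution in $\mathbb R^{n+1}$. We have just shown that none exists. This proves Theorem 3. ∎
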